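\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\allowdisplaybreaks

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}\newtheorem{rem}{Remark}

\newcommand{\E}{\mathrm{E}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\def\A{\mathbf{A}}\def\C{\mathbf{C}}\def\G{\mathbf{G}}\def\I{\mathbf{I}}
\def\N{\mathbf{N}}\def\Q{\mathbf{Q}}\def\R{\mathbf{R}}\def\V{\mathbf{V}}
\def\Y{\mathbf{Y}}\def\Z{\mathbf{Z}}\def\bO{\mathbf{O}}
\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}\def\bd{\mathbf{d}}\def\e{\mathbf{e}}
\def\g{\mathbf{g}}\def\h{\mathbf{h}}\def\s{\mathbf{s}}\def\bv{\mathbf{v}}
\def\w{\mathbf{w}}\def\x{\mathbf{x}}\def\y{\mathbf{y}}\def\z{\mathbf{z}}
\def\bl{\boldsymbol{\ell}}\def\bxi{\boldsymbol{\xi}}\def\bz{\boldsymbol{\zeta}}
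\def\Sig{\boldsymbol{\Sigma}}\def\Gam{\boldsymbol{\Gamma}}

\begin{document}

\title{\bf The Price of the Blessing of Dimensionality in Factor Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pooling many variables can reveal a latent factor that no small group of them displays. Data of this size are often split over machines or read as a stream. Does the benefit of pooling survive? We answer this question with no restriction on what a machine may compute. Suppose that the variables are observed at $T$ time points, that the pooled signal is $\Lambda>1$ times the threshold for principal component analysis (PCA), and that no single machine reaches this threshold. If each of a growing number of machines may send $L$ bits, where $T\log^3T\le L\le T^{2-\eta}$, then the number of communication rounds needed is $(1+o(1))\log(T^2/L)/\log\Lambda$. With fewer rounds every estimator is asymptotically orthogonal to the factor. With more rounds a Chebyshev iteration reproduces the pooled estimator. The same argument gives the exact cost of limited memory. One-pass PCA in dimension $T$ with nearly linear memory needs $(1+o(1))\log T$ times as many samples as ordinary PCA, and Oja's algorithm attains this bound, constant included. Both results rest on an inequality that bounds the Fisher information in a message by the information that its sender has already received.
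\end{abstract}

\section{Introduction}
\label{sec:1}

In a factor model every observed variable carries some information on the common factors, so the factors are best estimated from as many variables as possible \citep{FLM13}. \citet{LCFW16} studied this blessing of dimensionality when only a target set of variables is of interest. To make the use of all variables affordable, they divided the variables into $M$ groups, estimated the factors within each group, and averaged. They gave rates matching those of the pooled analysis for fixed $M$ and pervasive factors, and they cautioned that efficiency might be lost as $M$ grows.

In that setting each group already estimates the factors well on its own. Auxiliary variables matter most in the opposite situation, where a factor is invisible in every group and visible in their union. Can some better way of dividing and conquering recover such a factor? If so, at what price?

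Consider the model
\begin{equation}
\label{eq:1}
y_{it}=b_if_t+u_{it},\qquad i=1,\ldots,p,\quad t=1,\ldots,T,
\end{equation}
where the $u_{it}$ are standard normal, the loadings $b_i$ are $N(0,\beta/T)$, and $(f_1,\ldots,f_T)'=\sqrt T\bv$ with $\bv$ uniform on the unit sphere, all independently. Given $\bv$, the rows of $\Y=(y_{it})$ are i.i.d.\ $N(\mathbf 0,\Sig)$ with $\Sig=\I_T+\beta\bv\bv'$. Thus \eqref{eq:1} is also the standard model for PCA with $p$ samples in dimension $T$. The rows are divided into blocks $\Y_1,\ldots,\Y_M$ of $n=p/M$ rows each, and machine $m$ holds $\Y_m$. The first block is the target set $S$. Define the local and the pooled signal-to-noise ratios
\[
\lambda=\beta^2n/T,\qquad \Lambda=\beta^2p/T=M\lambda .
\]
There are three ways to estimate $\bv$.
\begin{itemize}
\item Method 1: Apply PCA to $\Y_1$. The estimate has a non-vanishing correlation with $\bv$ if $\lambda>1$, and not if $\lambda<1$ \citep{BBP05,P07}.
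\item Method 2: Apply PCA to $\Y$. The same holds with $\Lambda$ in place of $\lambda$.
\item Method 3: Let the machines exchange arbitrary messages for $r$ rounds, each machine sending at most $L$ bits. Then form any estimator from $\Y_1$ and the messages.
\end{itemize}
The case in question is $\lambda<1<\Lambda$. Our main result is that every version of Method 3 satisfies
\begin{equation}
\label{eq:2}
\E(\hat\bv'\bv)^2\le C\kappa^r\,\frac{T+L}{T^2},
\end{equation}
where $\kappa$ is at most a constant multiple of $\Lambda$, and can be taken arbitrarily close to $\Lambda$ when $\lambda$ is small. A Chebyshev iteration shows that the resulting bound on $r$ is exact to first order as $M\to\infty$. In particular, if $\Lambda$ is bounded, then a bounded number of rounds can deliver the blessing of dimensionality only with messages of order $T^2$ bits, the size of a whole Gram matrix. For streaming data the argument shows that a one-pass algorithm with $L$ bits of memory needs about $\beta^{-2}T\log(T^2/L)$ samples. All these bounds are unconditional.

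Distributed PCA has been studied mainly through particular algorithms, both one-round \citep{FWWZ19} and iterative \citep{GSS17,CLLY22}. General lower bounds for distributed and memory-limited estimation were developed by \citet{BGMNW16}, \citet{BHO20} and \citet{DH24}. They control the amount of communication and are insensitive to how it is divided into rounds. The closest earlier results restrict the form of the messages. \citet{SER18} proved that PCA needs a logarithmic number of matrix-vector products. \citet{KW23} proved that recovering a low-rank $T\times T$ matrix needs $\Omega(\log(T^2/k)/\log\log T)$ rounds of $k$ linear measurements. For streams, order $T\log T$ samples are known to suffice \citep{MCJ13} and to be necessary for online gradient descent \citep{BGJ21}, while the space lower bounds of \citet{PX24} concern adversarial data. To our knowledge, \eqref{eq:2} is the first logarithmic lower bound on rounds for this model that allows arbitrary messages, and its streaming version is the first proof that every algorithm with subquadratic memory must pay the logarithmic factor.

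We borrow the plan of bounding the growth of information round by round from \citet{SER18}, and the use of Fisher information of a transcript from \citet{BHO20}. Our proof also uses the Brownian decomposition of \citet{F85} and a pigeonhole argument in the spirit of the pinning lemma of \citet{M08}. The new ingredient is Proposition \ref{pro:2}.

Section \ref{sec:2} studies the Fisher information contained in the messages. Section \ref{sec:3} gives the lower bound \eqref{eq:2}, and Section \ref{sec:4} gives a method that attains it. Section \ref{sec:5} treats streaming data. The proofs are collected in the Appendix.

We write $\norm\cdot$ for the Euclidean and operator norms, $\norm\cdot_F$ for the Frobenius norm, and $\norm{\bxi}_2=(\E\norm\bxi^2)^{1/2}$ for a random vector. The standard Gaussian law in any dimension is $\Phi$. Mutual information is $I(\cdot\,;\cdot)$. The Kullback--Leibler divergence of the law of $\bxi$ from $Q$ is $D(\bxi\,\|\,Q)$, and $D(\bxi\mid\mathcal F\,\|\,Q)$ is the expected divergence of its conditional law given $\mathcal F$. Positive constants $c,C$ depend only on the number $\eta$ introduced below, unless we say otherwise, and $C_\eps$ may also depend on $\eps$.

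\section{Fisher Information of the Messages}
\label{sec:2}

A \emph{protocol} runs for $r$ rounds. In round $j$, machine $m$ broadcasts a binary string $\pi_{j,m}$ of prescribed length, possibly zero. The string is a measurable function of $\Y_m$, of the transcript $\Pi_{j-1}$ of all earlier rounds, and of random seeds. Each machine sends at most $L$ bits in total. A coordinator who processes the messages and replies at any length adds nothing to this model. Since we bound average performance, we may fix the seeds and consider deterministic protocols. We assume that for a fixed $\eta\in(0,1)$,
\begin{enumerate}
\item[(i)] $n\ge\eta T$ and $\lambda\le1-\eta$.
\end{enumerate}

It is convenient to write $\bv=\x/\norm\x$ with $\x\sim N(\mathbf 0,\I_T)$ and to regard $\x$ as the parameter. Then $\norm\x$ is independent of $(\bv,\Y)$. Let $\bl_m$ be the gradient in $\x$ of the log-likelihood of $\Y_m$, and put
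\[
\s_{j,m}=\E(\bl_m\mid\x,\Pi_j),\qquad \s_j=\sum_m\s_{j,m},\qquad \s_{j,-m}=\s_j-\s_{j,m},\qquad J_j=\norm{\s_j}_2^2 .
\]
The vector $\s_j$ is the score of $\Pi_j$. Hence $J_j$ is the trace of the Fisher information in the first $j$ rounds, averaged over $\x$, and $J_0=0$. The following facts are standard.

\begin{pro}
\label{pro:1}
(1) $J_j=\sum_m\norm{\s_{j,m}}_2^2$, and each $\s_{j,m}$ is orthogonal to $\bv$.

(2) $\s_{j,m}=\E(\bl_m\mid\x,\Pi_{j-1},\pi_{j,m})$. It equals $\s_{j-1,m}$ if machine $m$ is silent in round $j$.

(3) Given $(\Y_m,\Pi_j)$, the log-density of $\x$ has gradient $-\x+\bl_m+\s_{j,-m}$.

(4) $I(\Y_m;\Pi_j\mid\x)\le L$.
\end{pro}

Condition (i) implies that a machine which sees only its own data has a nearly Gaussian posterior for $\x$, with a bounded covariance matrix $\R_m$.

\begin{lem}
\label{lem:1}
Assume (i) and $T\ge5$. There is a symmetric matrix function $\A(\cdot)$, with $\A(\Y_m\bO)=\bO'\A(\Y_m)\bO$ for every orthogonal $\bO$, such that
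\[
\A_m=\A(\Y_m),\quad \R_m=(\I-\A_m)^{-1},\quad \G_m=\R_m-\I,\quad \e_m=\bl_m-\A_m\x
\]
have the following properties.

(1) $c\I\preceq\R_m\preceq C\I$ and $\norm{\G_m}\le C\sqrt\lambda$. The map $\Y_m\mapsto\G_m$ is $C\sqrt{\lambda/T}$-Lipschitz in the Frobenius norm.

(2) $\E\norm{\e_m}^2\le C\lambda$, $\E\norm{\bl_m}^4\le C\lambda^2T^2$ and $\E(\tr\G_m)^2\le C\lambda T$.

(3) For every unit vector $\w\perp\bv$, $\E(\norm{\G_m\w}^2\mid\bv)\le\lambda\{(1-\sqrt\lambda)^{-3}+CT^{-1/2}\}$.
\end{lem}

We can now state the central inequality.

\begin{pro}
\label{pro:2}
Assume (i) and $T\ge5$. For every protocol, all $j$ and $m$, and every $\eps\in(0,1)$,
\begin{equation}
\label{eq:3}
\norm{\s_{j,m}}_2\le\norm{\G_m\s_{j-1,-m}}_2+C\sqrt{\eps\lambda J_{j-1}}+C_\eps\sqrt{\lambda(1+L/T)} .
\end{equation}
\end{pro}

\begin{rem}
\label{rem:1}
Inequality \eqref{eq:3} has a simple interpretation. The messages of the other machines shift the posterior mean of machine $m$ by roughly $\R_m\s_{j-1,-m}$. The part of this shift that is due to its own data is $\G_m\s_{j-1,-m}$. The machine can pass this part on. Anything else that it sends is worth only a constant multiple of $\lambda/T$ per bit, because it does not know in which direction to look. The coefficient of the first term is exactly one, and this is the source of the sharp constants below.
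\end{rem}

\section{Lower Bounds for Factor and Covariance Estimation}
\label{sec:3}

Let $\bb_S=(b_1,\ldots,b_n)'$, so that the covariance matrix of the target variables is $\Sig_S=\I_n+\bb_S\bb_S'$, with the factor normalized to unit variance. In the next theorem $\hat\bv$ is any unit vector and $\hat\Sig_S$ is any matrix computed from $(\Y_1,\Pi_r)$.

\begin{thm}
\label{thm:1}
Assume (i) and $\Lambda\ge1$. For every protocol with $r$ rounds and $L$ bits per machine, the following hold.

(1) $\E(\hat\bv'\bv)^2\le C(C\Lambda)^r(T+L)/T^2$.

(2) For each $\eps>0$ there is $\lambda_\eps>0$, depending only on $\eps$ and $\eta$, such that if $\lambda\le\lambda_\eps$, then
\[
\E(\hat\bv'\bv)^2\le C_\eps\{(1+\eps)\Lambda\}^r\,(T+L)/T^2 .
\]

(3) Let $\rho$ be the bound in (1), or the bound in (2) when it applies. Then
\[
\E\norm{\hat\Sig_S-\Sig_S}_F^2\ge(1-C\rho)\,\E\norm{\I_n-\Sig_S}_F^2 .
\]
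\end{thm}

\begin{rem}
\label{rem:2}
Averaging local factor estimates is a protocol with $r=1$ and $L=O(T\log T)$. By (1), its squared correlation with the factor is $O(\Lambda\log T/T)$ once $M\ge\Lambda/(1-\eta)$, and no other choice of local summaries or of aggregation rule does better. If instead $M\le\Lambda/(1+\eta)$ and $n\ge T$, Method 1 already has a non-vanishing correlation. So when $\Lambda\log T=o(T)$, the critical number of groups for one-round divide-and-conquer is $M=\Lambda$. Beyond it, one round needs $L\ge cT^2/\Lambda$ bits per machine.
\end{rem}

\begin{rem}
\label{rem:3}
Part (3) says that when $\rho\to0$, no protocol improves to first order on the trivial estimator $\I_n$ of the target covariance. In contrast, let $\beta$, $M$ and $n/T\ge2$ be fixed with $\Lambda>1$. Then \eqref{eq:A5} and (F4) in the Appendix show that the pooled Bayes estimator removes a fixed fraction of this risk.
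\end{rem}

\begin{rem}
\label{rem:4}
The bounds on the Bayes risk are also minimax lower bounds over any parameter class that supports the prior in \eqref{eq:1}. They extend to $K$ factors with uniformly distributed orthonormal directions and independent Gaussian loadings. Indeed, revealing $K-1$ of the directions to all machines and projecting them out leaves model \eqref{eq:1} in dimension $T-K+1$.
\end{rem}

\section{An Optimal Divide-and-Conquer Method}
\label{sec:4}

The following scheme is a distributed form of the classical block Chebyshev iteration; see \citet{MM15} for a modern analysis of such methods. Let
\[
\N=\frac{\Y'\Y-(p+T)\I}{2\sqrt{pT}},\qquad k=\Big\lfloor\frac{L}{T\log^3T}\Big\rfloor .
\]

\medskip
\noindent{\bf Iterated Divide-and-Conquer Scheme}
\begin{enumerate}
\item Draw a common $T\times k$ standard Gaussian matrix $\Z_0$.
\item In round $j$, machine $m$ broadcasts $\Y_m'\Y_m\Z_{j-1}$, rounded to $O(\log T)$ bits per entry. Summing the messages gives $\N\Z_{j-1}$.
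\item Set $\Z_1=\N\Z_0$, and $\Z_j=2\N\Z_{j-1}-\Z_{j-2}$ for $j\ge2$.
\item After $r$ rounds, return the leading left singular vector $\bar\bv$ of $\Z_r$.
\end{enumerate}

Let $\hat\bv^{(2)}$ be the leading eigenvector of $\Y'\Y$, the estimator of Method 2, and define
\[
r_*=\frac{\log(T^2/L)}{\log\Lambda}.
\]

\begin{thm}
\label{thm:2}
Let $T\to\infty$ with $n\ge T$, $p\le T^{1/\eta}$, $\lambda\le1-\eta$, $\Lambda\ge1+\eta$ and $T\log^3T\le L\le T^{2-\eta}$. Fix $\eps\in(0,1)$.

(1) With $r=\lceil(1+\eps)r_*\rceil$, the scheme uses at most $L$ bits per machine for large $T$, and
\[
|\bar\bv'\hat\bv^{(2)}|=1-o_P(1),\qquad (\bar\bv'\bv)^2=\frac{\Lambda-1}{\Lambda+\beta}+o_P(1).
\]

(2) If $M\to\infty$ and $r\le(1-\eps)r_*$, then $\E(\hat\bv'\bv)^2\to0$ for every protocol and every estimator. For arbitrary $M$, the same holds if $r\le cr_*$.
\end{thm}

\begin{rem}
\label{rem:5}
For example, if $\Lambda$ is fixed, $M\to\infty$ and $L=T^a$ with $1<a<2$, the optimal number of rounds is $(2-a+o(1))\log T/\log\Lambda$. The lower bound holds however slowly or quickly $M$ grows, subject to the stated conditions. For bounded $M$ we determine the number of rounds only up to a constant factor.
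\end{rem}

\section{Streaming Data}
\label{sec:5}

Suppose now that a single machine reads the rows $\y_1,\ldots,\y_p$ of $\Y$ in order, possibly several times, and keeps only $L$ bits between two rows. Its updates are arbitrary and may be randomized. Its output $\hat\bv$ is a unit vector determined by the final memory state. With unlimited memory, a non-vanishing correlation is possible as soon as $p\ge(1+\eps)T/\beta^2$.

\begin{thm}
\label{thm:3}
Let $\beta\le\beta_0$. The constants below depend only on $\beta_0$ and, where indicated, on $\eps$.

(1) For every $\eps>0$, every one-pass algorithm satisfies
\[
\E(\hat\bv'\bv)^2\le C_\eps\exp\{(1+\eps)\beta^2p/T\}\,(T+L)/T^2 .
\]

(2) Every algorithm with $q$ passes satisfies
\[
\E(\hat\bv'\bv)^2\le C\exp\{Cq(1+\beta^2p/T)\}\,(T+L)/T^2 .
\]

(3) Fix $\beta>0$ and let $p=\lceil\beta^{-2}T\log T\rceil$. The iteration of \citet{O82}, in the form
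\[
\w_i=\w_{i-1}+\frac\beta T(\y_i\y_i'-\I)\w_{i-1},\qquad \w_0\sim\Phi,\qquad \hat\bv=\w_p/\norm{\w_p},
\]
can be run with $L=O(T\log T)$ and has $\liminf_T\E(\hat\bv'\bv)^2>0$.
\end{thm}

\begin{rem}
\label{rem:6}
For fixed $\beta$ and $CT\log T\le L\le T^{1+o(1)}$, parts (1) and (3) show that the sample size needed in one pass is $(1+o(1))\beta^{-2}T\log T$. The logarithmic factor remains necessary for any memory $L\le T^{2-\eta}$. By part (2), an algorithm with such memory and $p=O(T/\beta^2)$ samples must make order $\log T$ passes. Part (3) is included to certify the constant; its order is known \citep{MCJ13,BGJ21}.
\end{rem}

\newpage
\begin{center}{\Large\bf Appendix}\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{A.\arabic{section}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\section{Standard Facts}
\label{sec:A1}

We write $W_2$ for the quadratic Wasserstein distance between the laws of two random vectors.

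\begin{enumerate}
\item[(F1)] If $\g\sim N(\mathbf 0,\C)$, then $W_2^2(\bxi,\g)\le2\norm\C\,D(\bxi\,\|\,N(\mathbf 0,\C))$ \citep{T96}. In particular $\norm{\E\bxi}^2\le2D(\bxi\,\|\,\Phi)$. If $\bxi$ has density $H$ with respect to $Q=N(\ba,\sigma^2\I)$, then $D(\bxi\,\|\,Q)\le\frac{\sigma^2}2\E\norm{\nabla\log H(\bxi)}^2$ \citep{G75}.

\item[(F2)] A $1$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ with probability at most $e^{-t^2/2}$. For an $n\times T$ standard Gaussian matrix, the $T$ singular values (counting zeros) lie in $[\sqrt n-\sqrt T-t,\sqrt n+\sqrt T+t]$ with probability at least $1-2e^{-t^2/2}$ \citep{DS01}.

\item[(F3)] With $|\Y|=(\Y'\Y)^{1/2}$, we have $\norm{\,|\Y|-|\tilde\Y|\,}_F\le\sqrt2\norm{\Y-\tilde\Y}_F$ \citep{AY81}. A Lipschitz real function, applied to symmetric matrices, has the same Lipschitz constant in the Frobenius norm.

\item[(F4)] Let $T\le p\le T^{C}$, and let $\Lambda$ converge to a limit in $(1,\infty)$. Then the largest eigenvalue of $\N$ is $(\Lambda^{1/2}+\Lambda^{-1/2})/2+o_P(1)$, and $(\bv'\hat\bv^{(2)})^2=(\Lambda-1)/(\Lambda+\beta)+o_P(1)$ \citep[Section 2]{BKYY16}.
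\end{enumerate}

We also use integration by parts. Suppose that, given $\mathcal F$, the log-density of $\x$ has gradient $-\R^{-1}\x+\h$. Let $\R$ and the symmetric matrix $\Q$ be $\mathcal F$-measurable. Testing against the vector field $\R\Q\x$ gives
\begin{equation}
\label{eq:A1}
\E(\x'\Q\x\mid\mathcal F)=\tr(\R\Q)+\E(\h'\R\Q\x\mid\mathcal F).
\end{equation}
Each posterior density of $\x$ to which we apply this is a Gaussian density times a smooth positive function of $\x/\norm\x$, so the singularity at the origin is harmless for $T\ge5$. The bounds in Theorems \ref{thm:1} and \ref{thm:3}(1)--(2) are trivial for bounded $T$ after enlarging the constants. In their proofs we take $T$ large.

\section{Proofs of Results in Section \ref{sec:2}}
\label{sec:A2}

\begin{proof}[\textbf{Proof of Proposition \ref{pro:1}.}]
The event that $\Pi_j$ takes a given value is a product $\prod_m\mathcal A_{j,m}$, where $\mathcal A_{j,m}$ is the set of values of $\Y_m$ consistent with the messages of machine $m$. This set is determined by $\Pi_{j-1}$ and $\pi_{j,m}$. The blocks are independent given $\x$, so they remain independent given $(\x,\Pi_j)$, and
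\[
\s_{j,m}=\E(\bl_m\mid\x,\Y_m\in\mathcal A_{j,m})=\nabla_\x\log P(\Y_m\in\mathcal A_{j,m}\mid\x).
\]
This gives (2), and (3) follows from Bayes' formula. For $m\ne m'$, conditional independence gives $\E(\s_{j,m}'\s_{j,m'})=\E(\bl_m'\bl_{m'})=0$. The likelihood does not depend on $\norm\x$, so the scores are orthogonal to $\bv$. This proves (1). Finally, given $\x$, conditioning on the other blocks can only increase the information in (4). Given these blocks, $\Pi_j$ is determined by the at most $L$ bits sent by machine $m$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:1}.}]
We drop the index $m$. By (i), $\beta\le\sqrt{\lambda/\eta}$. Put
\[
\omega(s)=\frac{\beta\{s^2-n(1+\beta)\}}{(1+\beta)T},\qquad \A^0=\omega(|\Y|)=\frac{\beta}{(1+\beta)T}\{\Y'\Y-n(1+\beta)\I\}.
\]
Let $s_-=(\sqrt n-2\sqrt T)_+$ and $s_+=\sqrt n+(1+\eta')\sqrt T$ with $\eta'\le1$. On $[s_-,s_+]$ we have $|\omega|\le C\sqrt\lambda$ and $|\omega'|\le C\sqrt{\lambda/T}$. A direct calculation gives $1-\omega(\sqrt n+\sqrt T)=(1-\sqrt\lambda)^2/(1+\beta)$. We may therefore choose $\eta'>0$, depending only on $\eta$, so that $1-\omega(s_+)\ge(1-\sqrt\lambda)^3/(1+\beta)$.

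Define $\A$ by clipping the eigenvalues of $|\Y|$ to $[s_-,s_+]$ and then applying $\omega$. Then
\begin{equation}
\label{eq:A2}
\norm\R\le(1+\beta)(1-\sqrt\lambda)^{-3},
\end{equation}
and part (1) follows from (F3). The zero $\sqrt{n(1+\beta)}$ of $\omega$ lies in $[s_-,s_+]$, so $\A^2\preceq(\A^0)^2$.

Next we show that clipping is rare. Condition on $\bv$ and write $\Y=\Z\Sig^{1/2}$ with $\Z$ standard Gaussian. Compare the process $\ba'\Z\w$ with $\norm\w\,\g'\ba+\tilde\g'\w$, where $\ba$ and $\Sig^{-1/2}\w$ are unit vectors and $\g,\tilde\g$ are independent standard Gaussian vectors. The squared increments of the second process exceed those of the first by
\[
(\norm\w-\norm{\tilde\w})^2+2(\norm\w\norm{\tilde\w}-\w'\tilde\w)(1-\ba'\tilde\ba)\ge0 .
\]
The Sudakov--Fernique inequality, with $t=|\bv'\Sig^{-1/2}\w|$, gives
\[
\E\norm\Y\le\max_{0\le t\le1}\big\{\sqrt{n(1+\beta t^2)}+\sqrt{T(1-t^2)}\big\}+C\le\sqrt n+\sqrt T+C,
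\]
because $\beta\sqrt n\le\sqrt T$. The smallest eigenvalue of $|\Y|$ is at least that of $|\Z|$. Hence (F2) yields $P(\A\ne\A^0)\le Ce^{-cT}$ and $\E\norm{\A^0}^4\le C\lambda^2$.

Up to a term free of $\x$, the log-likelihood is $\beta\norm{\Y\bv}^2/\{2(1+\beta)\}$. Thus $\bl=T\norm\x^{-2}(\I-\bv\bv')\A^0\x$, which gives the bound on $\E\norm\bl^4$. Moreover,
\[
\e=\Big(\frac T{\norm\x^2}-1\Big)\A^0\x+(\A^0-\A)\x-\frac{T\,\bv'\A^0\bv}{\norm\x^2}\,\x .
\]
Here $T\bv'\A^0\bv$ is distributed as $\beta(\chi_n^2-n)$, and $\norm\x$ is independent of $(\bv,\Y)$. Each of the three terms has second moment at most $C\lambda$.

Given $\Y$, the log-density of $\x$ has gradient $-\R^{-1}\x+\e$, and $\E(\norm\x^2\mid\Y)=T$. So \eqref{eq:A1} with $\Q=\I$ gives $\tr\G=-\E(\e'\R\x\mid\Y)$. The Cauchy--Schwarz inequality completes part (2).

For (3), we use the Gaussian moment identity
\begin{equation}
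\label{eq:A3}
\E\norm{(\y\y'-\Sig)\w}^2=\tr(\Sig)\,\w'\Sig\w+\norm{\Sig\w}^2,\qquad \y\sim N(\mathbf 0,\Sig).
\end{equation}
It gives $\E\norm{\A\x}^2\le T\,\E\norm{\A^0\bv}^2=\lambda(T+1+2\beta)/(1+\beta)$. By \eqref{eq:A1} with $\Q=\A^2$,
\[
\E\,\tr(\R\A^2)\le\lambda T/(1+\beta)+C\lambda\sqrt T .
\]
Since $\G=\R\A$, \eqref{eq:A2} gives $\E\,\tr\G^2\le\lambda T(1-\sqrt\lambda)^{-3}+C\lambda\sqrt T$. By rotational symmetry, $\E(\G^2\mid\bv)$ acts on $\bv^\perp$ as a scalar, and this scalar is at most $\E\,\tr\G^2/(T-1)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{pro:2}.}]
Write $\Y,\A,\R,\G,\e$ for the quantities of machine $m$, and let $\cT=(\Pi_{j-1},\pi_{j,m})$. The pairs $(\Y,\cT)$ and $(\Y,\Pi_{j-1})$ determine each other. By Proposition \ref{pro:1}(3), the conditional law of $\x$ given $(\Y,\cT)$ has a density $H$ with respect to $N(\mathbf 0,\R)$, and
\[
\h:=\nabla\log H(\x)=\e+\s_{j-1,-m},\qquad J:=\norm\h_2^2\le2J_{j-1}+C\lambda .
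\]

\emph{Step 1: a Brownian decomposition of $\x$.}
Choose a constant $\delta_0>0$ with $\R\succeq2\delta_0\I$. A $N(\mathbf 0,\R)$ vector is the sum of a $N(\mathbf 0,\R-\delta_0\I)$ vector and an independent standard Brownian motion at time $\delta_0$. Given $(\x,\Y,\cT)$, draw $(\w_t)_{t\le\delta_0}$ from the conditional law of this Brownian motion given that the sum equals $\x$. Put $\x_t=\x-\w_t$. Then
\begin{equation}
\label{eq:A4}
\w_t\mid(\x,\Y,\cT)\ \sim\ N(t\R^{-1}\x,\ t\I-t^2\R^{-1}).
\end{equation}
Given $(\Y,\cT)$, the law of $(\x_{\delta_0},\w)$ has density $H(\x)$ with respect to the Gaussian law just described. Let $H_t(\z)=\int H(\z+\sqrt t\,\g)\Phi(d\g)$. It follows that for $t'<t$, given $(\Y,\cT)$ and $(\x_u)_{u\ge t}$, the increment $\w_t-\w_{t'}$ has density proportional to $H_{t'}(\x_t+\cdot)$ with respect to $N(\mathbf 0,(t-t')\I)$. It also follows that
\[
\bd_t:=\nabla\log H_t(\x_t)=\E\{\h\mid\Y,\cT,(\x_u)_{u\ge t}\}.
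\]
Thus $\bd_t$ is a martingale as $t$ decreases to zero, and its terminal value is $\h$.

\emph{Step 2: a time scale at which the increment is nearly Gaussian.}
Martingale increments are orthogonal. Hence, among the times $\delta_0\eps^k$ with $0\le k<\lceil1/\eps\rceil$, there is a nonrandom $\delta$ for which
\[
\norm{\bd_{\eps\delta}-\bd_\delta}_2^2\le\eps J .
\]
Note that $1/\delta\le C_\eps$. With a new independent $\bxi\sim\Phi$, define
\[
\hat\bd=\bd_\delta+\sqrt{\eps J/T}\,\bxi,\qquad \bz=\frac{\w_\delta-\delta\hat\bd}{\sqrt\delta},\qquad \cG=(\cT,\x_\delta,\hat\bd).
\]
Then $\x=\x_\delta+\delta\hat\bd+\sqrt\delta\bz$ is a function of $(\cG,\bz)$.

Given $(\Y,\cG)$, split $\w_\delta$ into $\w_\delta-\w_{\eps\delta}$ and $\w_{\eps\delta}$. Compare these two increments with independent Gaussian vectors of means $(1-\eps)\delta\hat\bd$ and $\eps\delta\hat\bd$ and covariances $(1-\eps)\delta\I$ and $\eps\delta\I$. By Step 1, the gradients of the successive relative log-densities are $\bd_{\eps\delta}-\hat\bd$ and $\h-\hat\bd$. Data processing, the chain rule and the logarithmic Sobolev inequality in (F1) give
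\[
\Delta:=D(\bz\mid\Y,\cG\,\|\,\Phi)\le\frac\delta2\norm{\bd_{\eps\delta}-\hat\bd}_2^2+\frac{\eps\delta}2\norm{\h-\hat\bd}_2^2\le2\eps\delta J .
\]

\emph{Step 3: $\cG$ reveals little about $\Y$.}
By convexity and the chain rule,
\[
K:=D(\Y\mid\cG\,\|\,\Phi)\le D(\Y\mid\x\,\|\,\Phi)+I(\Y;\cT\mid\x)+I(\Y;\x_\delta\mid\x,\cT)+I(\Y;\hat\bd\mid\x,\x_\delta,\cT).
\]
The first term is $n\{\beta-\log(1+\beta)\}/2\le T$. The second is at most $L$ by Proposition \ref{pro:1}(4). The third is at most the expected divergence of the law \eqref{eq:A4} from $N(\mathbf 0,\delta\I)$, which is at most $CT$ because $\delta\R^{-1}\preceq\I/2$. The fourth is at most $\norm{\bd_\delta}_2^2\,T/(2\eps J)\le T/(2\eps)$. Hence $K\le L+C_\eps T$.

\emph{Step 4: conclusion.}
Let $\G_0=\G-(\tr\G/T)\I$. By Lemma \ref{lem:1}(1), the matrix $\G_0/(C\sqrt\lambda)$ satisfies the assumptions of Lemma \ref{lem:A1} for a suitable $C$. Applying that lemma conditionally on $\cG$ and averaging, we get
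\[
\norm{\E(\G_0\bz\mid\bz,\cG)}_2^2\le C\lambda(\Delta+1+K/T).
\]
By (F1), $\E(\norm\bz^2\mid\Y,\cG)$ is at most $2T$ plus four times the conditional divergence of $\bz$ from $\Phi$. Lemma \ref{lem:1} then gives $\norm{(\tr\G/T)\bz}_2^2\le C\lambda(1+\Delta)$. So the last display also holds with $\G$ in place of $\G_0$.

Since $\A=\G\R^{-1}$, \eqref{eq:A4} gives $\A\x=\delta^{-1}\E(\G\w_\delta\mid\x,\Y,\cT)$. By Proposition \ref{pro:1}(2),
\[
\s_{j,m}=\E(\A\x+\e\mid\x,\cT)=\E\big(\e+\G\hat\bd+\delta^{-1/2}\G\bz\ \big|\ \x,\cT\big).
\]
The pair $(\x,\cT)$ is a function of $(\cG,\bz)$, so Jensen's inequality yields
\[
\norm{\s_{j,m}}_2\le\norm\e_2+\norm{\G\hat\bd}_2+C\sqrt{\lambda(\Delta+1+K/T)/\delta}.
\]
The matrix $\G$ is a function of $\Y$, so $\norm{\G\bd_\delta}_2\le\norm{\G\h}_2$. Therefore
\[
\norm{\G\hat\bd}_2\le\norm{\G\s_{j-1,-m}}_2+C\lambda+C\sqrt{\eps\lambda J}.
\]
Inserting $\Delta/\delta\le2\eps J$, the bound on $K$ and the bound on $J$ proves \eqref{eq:3}.
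\end{proof}

\section{Proofs of Results in Sections \ref{sec:3}--\ref{sec:5}}
\label{sec:A3}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:1}.}]
We first relate the risk to $J_r$. Apply \eqref{eq:A1} given $(\Y_1,\Pi_r)$, with $\Q=\hat\bv\hat\bv'$ and $\h=\e_1+\s_{r,-1}$. This gives $\norm{\hat\bv'\x}_2^2\le C+C\norm\h_2\norm{\hat\bv'\x}_2$. Since $\norm\x$ is independent of $(\hat\bv,\bv)$,
\begin{equation}
\label{eq:risk}
\E(\hat\bv'\bv)^2=\E(\hat\bv'\x)^2/T\le C(1+J_r)/T .
\end{equation}
Next, apply Minkowski's inequality over $m$ to \eqref{eq:3}. Let $\bar\G$ be the $MT\times T$ matrix obtained by stacking $\G_1,\ldots,\G_M$. Using $\s_{j-1,-m}=\s_{j-1}-\s_{j-1,m}$ and Proposition \ref{pro:1}(1), we obtain
\begin{equation}
\label{eq:rec}
\sqrt{J_j}\le\norm{\bar\G\s_{j-1}}_2+C(\sqrt\lambda+\sqrt{\eps\Lambda})\sqrt{J_{j-1}}+C_\eps\sqrt{\Lambda(1+L/T)} .
\end{equation}

(1) We have $\norm{\bar\G}\le C\sqrt\Lambda$. Taking $\eps=1/2$ in \eqref{eq:rec} gives $J_j\le C\Lambda(J_{j-1}+1+L/T)$. Iterate and use \eqref{eq:risk}.

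(2) Let $\eps\le1/2$, and condition on $\bv$. If $\lambda_\eps$ is small and $T$ is large, Lemma \ref{lem:1}(3) gives $\E\norm{\bar\G\w}\le(1+\eps)\sqrt\Lambda$ for every unit vector $\w\perp\bv$. As a function of the standard Gaussian matrix $\Y\Sig^{-1/2}$, the quantity $\norm{\bar\G\w}$ is $C\sqrt{\lambda/T}$-Lipschitz. By (F2), it exceeds $(1+2\eps)\sqrt\Lambda$ with probability at most $e^{-c\eps^2MT}$.

Take a union bound over an $\eps$-net of the unit sphere of $\bv^\perp$ with at most $(3/\eps)^T$ points. Since $\Lambda\ge1$, we have $M\ge1/\lambda_\eps$. So for small enough $\lambda_\eps$, outside an event of probability $e^{-c\eps^2MT/2}$,
\[
\norm{\bar\G\w}\le\frac{1+2\eps}{1-\eps}\sqrt\Lambda\,\norm\w\qquad\text{for all }\w\perp\bv .
\]
This applies to $\w=\s_{j-1}$, however that vector depends on the data. By Jensen's inequality and Lemma \ref{lem:1}(2), $\E\norm{\s_{j-1}}^4\le CM^4\lambda^2T^2$. The exceptional event therefore contributes at most $C\Lambda M^2\lambda Te^{-c\eps^2MT/4}\le C_\eps\Lambda$ to $\norm{\bar\G\s_{j-1}}_2^2$. If also $\lambda_\eps\le\eps$, then \eqref{eq:rec} becomes
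\[
\sqrt{J_j}\le(1+C\sqrt\eps)\sqrt{\Lambda J_{j-1}}+C_\eps\sqrt{\Lambda(1+L/T)} .
\]
Summing the geometric series gives $J_r\le C_\eps\{(1+C\sqrt\eps)^2\Lambda\}^r(1+L/T)$. Rename $\eps$ and use \eqref{eq:risk}.

(3) Let $\mathcal F=(\Y_1,\Pi_r)$. Given $(\mathcal F,\bv)$, the vector $\bb_S$ is Gaussian with mean $\beta\Y_1\bv/\{(1+\beta)\sqrt T\}$ and covariance $\beta\I/\{(1+\beta)T\}$. With $\V=\E(\bv\bv'\mid\mathcal F)$,
\begin{equation}
\label{eq:A5}
\E(\bb_S\bb_S'\mid\mathcal F)=\frac{\beta}{(1+\beta)T}\,\I_n+\frac{\beta^2}{(1+\beta)^2T}\,\Y_1\V\Y_1' .
\end{equation}
Since $\V\succeq\mathbf 0$ has trace one, $\norm\V_F^2\le\norm\V\le1$. Taking $\hat\bv$ to be the leading eigenvector of $\V$ shows that $\E\norm\V\le\rho$. Also $\norm{\Y_1}^2\le Cn$ apart from an exponentially small tail, and we may assume $\rho\ge1/T$. Hence
\[
\E\norm{\E(\bb_S\bb_S'\mid\mathcal F)}_F^2\le C\rho\,(\beta n/T)^2\le C\rho\,\E\norm{\bb_S\bb_S'}_F^2 .
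\]
The Bayes risk is $\E\norm{\bb_S\bb_S'}_F^2$ minus the left side, which proves (3).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:2}.}]
By passing to subsequences, we may assume that $\Lambda$ converges in $(1,\infty]$.

(1) Let $\nu_1\ge\cdots\ge\nu_T$ be the eigenvalues of $\N$. Write $\nu_1=(a+1/a)/2$ with $a\ge1$. We claim that $a=(1+o_P(1))\sqrt\Lambda$ and that the conclusion of (F4) about $\hat\bv^{(2)}$ holds. If the limit of $\Lambda$ is finite, this is (F4). If it is infinite, the claim follows from $\norm{\N-\frac12\sqrt\Lambda\,\bv\bv'}=O_P(1)$, which is a consequence of (F2) and $\beta\le1$.

Write $\Y=\Z\Sig^{1/2}$. The quadratic forms $\Y'\Y$ and $\Z'\Z$ agree on $\bv^\perp$, and $\Sig\succeq\I$. By interlacing and (F2), $|\nu_i|\le1+CT^{-1/4}$ for all $i\ge2$, with probability tending to one.

Without rounding, $\Z_r=P_r(\N)\Z_0$, where $P_r$ is the Chebyshev polynomial of degree $r=O(\log T)$. We have $|P_r(\nu_i)|\le2$ for $i\ge2$ and $P_r(\nu_1)\ge a^r/2$. Thus $\Z_r$ is the sum of a matrix of norm $O_P(\sqrt T)$ and the rank-one matrix $P_r(\nu_1)\hat\bv^{(2)}(\Z_0'\hat\bv^{(2)})'$. The variable $\norm{\Z_0'\hat\bv^{(2)}}^2$ is $\chi_k^2$. So with probability tending to one, the squared norm of the rank-one matrix is at least
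\[
k\Lambda^rT^{-o(1)}\ge T\,(T^2/L)^{\eps}\,T^{-o(1)}\ge T^{1+\eps\eta-o(1)} .
\]
This dominates $T$, and so $|\bar\bv'\hat\bv^{(2)}|\to1$ in probability.

With probability tending to one, $\norm\N\le C\sqrt\Lambda$, and $(C\Lambda)^r=T^{O(1)}$. Hence all messages are polynomially bounded, and rounding errors are amplified at most polynomially. With $O(\log T)$ bits per entry they change $\Z_r$ by $o_P(1)$. Each machine sends $O(rkT\log T)=o(L)$ bits.

(2) Suppose that $M\to\infty$. If $\Lambda\to\infty$, use Theorem \ref{thm:1}(1). Otherwise $\lambda\to0$, and we use Theorem \ref{thm:1}(2). In both cases \eqref{eq:2} holds for large $T$ with $\kappa\le\Lambda^{1+\eps/2}$. Therefore $\E(\hat\bv'\bv)^2\le C_\eps(L/T^2)^{\eps/2}\to0$. For arbitrary $M$, use Theorem \ref{thm:1}(1) and $\log(C\Lambda)\le C'\log\Lambda$, which holds because $\Lambda\ge1+\eta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:3}.}]
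Fix $\lambda_0\le1/4$, and cut the stream into blocks of $n=\lfloor\lambda_0T/\beta^2\rfloor$ rows, adding unused rows to fill the last block. For large $T$ we have $\lambda_0/2\le\lambda\le\lambda_0$, and (i) holds with $\eta$ depending only on $\lambda_0$ and $\beta_0$. Also $M\lambda\le\beta^2p/T+1$. An algorithm with $q$ passes yields a protocol with $qM$ rounds. In each round one machine processes its block and broadcasts the memory state, so each machine sends at most $qL$ bits. If machine $m$ speaks in round $j$, Proposition \ref{pro:1} gives $J_j\le J_{j-1}+\norm{\s_{j,m}}_2^2$.

(2) Take $\lambda_0=1/4$. By \eqref{eq:3}, $J_j\le C(J_{j-1}+1+qL/T)$. Iterate $qM$ times and use \eqref{eq:risk}.

(1) In a single pass, machine $m$ speaks only in round $m$. The vector $\s_{m-1,-m}$ is orthogonal to $\bv$, and it is independent of $\Y_m$ given $\x$. By Lemma \ref{lem:1}(3),
\[
\norm{\G_m\s_{m-1,-m}}_2^2\le\lambda\{(1-\sqrt\lambda)^{-3}+CT^{-1/2}\}J_{m-1}.
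\]
Choose first $\lambda_0$ small, then the parameter in Proposition \ref{pro:2} small, and then $T$ large, all in terms of $\eps$ and $\beta_0$. We obtain
\[
J_m\le\{1+(1+\eps)\lambda\}J_{m-1}+C_\eps\lambda(1+L/T).
\]
Hence $J_M\le C_\eps e^{(1+\eps)\lambda M}(1+L/T)$, and \eqref{eq:risk} completes the proof.

(3) Condition on $\bv$, and let $\mu=\beta^2/T$ and $a_i=\bv'\w_i$. Given the past, $\E a_i=(1+\mu)a_{i-1}$. Also, by \eqref{eq:A3} and the corresponding formula for the variance of $a_i$,
\begin{align*}
\E a_i^2&\le(1+\mu)^2a_{i-1}^2+C\mu\norm{\w_{i-1}}^2/T,\\
\E\norm{\w_i}^2&\le(1+\mu+C\mu/T)\norm{\w_{i-1}}^2+C\mu a_{i-1}^2 .
\end{align*}
Put $\alpha_i=(1+\mu)^{-2i}\E(a_0^2a_i^2)$ and $\gamma_i=(1+\mu)^{-2i}\E(a_0^2\norm{\w_i}^2)$. Then $\alpha_0=3$, $\gamma_0=T+2$, and for a constant $C_1$,
\[
\alpha_i\le\alpha_{i-1}+C_1\mu\gamma_{i-1}/T,\qquad \gamma_i\le(1-\mu+C_1\mu/T)\gamma_{i-1}+C_1\mu\alpha_{i-1}.
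\]
The quantity $\alpha_i+2C_1\gamma_i/T$ grows by a factor of at most $1+C\mu/T$ per step. Since $\mu p=\log T+o(1)$, it follows that $\alpha_i\le C$ for $i\le p$. The second recursion then gives $\gamma_p\le CTe^{-\mu p}+C\le C$. By the Cauchy--Schwarz inequality,
\[
\E\frac{a_p^2}{\norm{\w_p}^2}\ge\frac{\{\E(a_0a_p)\}^2}{\E(a_0^2\norm{\w_p}^2)}=\frac1{\gamma_p}\ge c .
\]
The same recursions show that the iteration multiplies the mean square of any vector by at most a polynomial in $T$. So rounding the iterates to $O(\log T)$ bits per coordinate changes $\w_p$ by $o_P(1)$. The event $\norm{\w_p}<1$ contributes at most $1$ to $\E(a_0a_p)=(1+\mu)^p$, and can be discarded in the last display. Rounding therefore does not affect the conclusion.
\end{proof}

\section{An Additional Lemma}
\label{sec:A4}
\setcounter{lem}{0}
\renewcommand{\thelem}{A.\arabic{lem}}

The following lemma shows that a traceless matrix, about which little is known, has a nearly unpredictable action on a nearly independent Gaussian vector.

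\begin{lem}
\label{lem:A1}
Let $\Gam(\cdot)$ map $n\times T$ matrices to symmetric $T\times T$ matrices of trace zero. Suppose that $\norm\Gam\le1/2$, that $\Gam(\Y\bO)=\bO'\Gam(\Y)\bO$ for orthogonal $\bO$, and that $\Gam$ is $T^{-1/2}$-Lipschitz in the Frobenius norm. For any random pair $(\Y,\bz)$, let $K=D(\Y\,\|\,\Phi)$ and $\Delta=D(\bz\mid\Y\,\|\,\Phi)$. Then, with an absolute constant $C$,
\[
\norm{\E\{\Gam(\Y)\bz\mid\bz\}}_2^2\le C(\Delta+1+K/T).
\]
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:A1}.}]
Let $\tilde\bz=\Gam\bz+(\I-\Gam^2)^{1/2}\tilde\bxi$, where $\Gam=\Gam(\Y)$ and $\tilde\bxi\sim\Phi$ is independent of $(\Y,\bz)$. Put $\z=(\bz,\tilde\bz)\in\mathbb R^{2T}$. By the chain rule and (F1),
\[
D(\z\,\|\,\Phi)\ge D(\tilde\bz\mid\bz\,\|\,\Phi)\ge\tfrac12\norm{\E(\Gam\bz\mid\bz)}_2^2 .
\]
It therefore suffices to bound $D(\z\,\|\,\Phi)$. We have
\[
D(\z\mid\Y\,\|\,N(\mathbf 0,\C_\Y))=\Delta,\qquad \C_\Y=\begin{pmatrix}\I&\Gam\\ \Gam&\I\end{pmatrix},
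\]
and the eigenvalues of $\C_\Y$ lie in $[1/2,3/2]$.

A $N(\mathbf 0,\C_\Y)$ vector can be written as $\z_0+\bxi/2$, with independent $\z_0\sim N(\mathbf 0,\C_\Y-\I/4)$ and $\bxi\sim\Phi$. Given $(\Y,\z)$, draw $(\z_0,\bxi)$ from the conditional law of this Gaussian pair given $\z_0+\bxi/2=\z$. This does not change the divergence from the Gaussian reference. By the chain rule and convexity,
\[
D(\z_0\mid\Y\,\|\,N(\mathbf 0,\C_\Y-\I/4))\le\Delta,\qquad D(\bxi\mid\z_0\,\|\,\Phi)\le\Delta .
\]

Let $\z_1\sim N(\mathbf 0,\frac34\I_{2T})$. We bound $W_2(\z_0,\z_1)$ in three steps. Write $\Q_\Y=(\C_\Y-\I/4)^{1/2}$. Let $\tilde\Y\sim\Phi$, and let $\g\sim\Phi$ be independent of $(\Y,\tilde\Y)$.

First, applying (F1) given $\Y$ shows that $W_2^2(\z_0,\Q_\Y\g)\le\frac52\Delta$.

Second, by (F1) we can couple $\Y$ and $\tilde\Y$ so that $\E\norm{\Y-\tilde\Y}_F^2\le2K$. The square root is $1$-Lipschitz on $[1/4,\infty)$. By (F3),
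\[
W_2^2(\Q_\Y\g,\Q_{\tilde\Y}\g)\le\E\norm{\Q_\Y-\Q_{\tilde\Y}}_F^2\le\E\norm{\C_\Y-\C_{\tilde\Y}}_F^2\le4K/T .
\]

Third, arrange the two halves of $\Q_{\tilde\Y}\g$ as the columns of a $T\times2$ matrix $\V$. The law of $\V$ is invariant under left multiplication by orthogonal matrices. So $\V=\mathbf U(\V'\V)^{1/2}$, where $\mathbf U$ is a uniformly distributed orthonormal pair. Since $\tr\Gam=0$, given $\tilde\Y$ the matrix $\V'\V$ has mean $\frac34T\I_2$, and its entries have variances at most $CT$. Hence
\[
\E\norm{\V-\sqrt{3T/4}\,\mathbf U}_F^2\le\frac4{3T}\,\E\norm{\V'\V-\tfrac34T\I_2}_F^2\le C .
\]
The same argument applies to $\z_1$, and so $W_2^2(\Q_{\tilde\Y}\g,\z_1)\le C$.

Together these steps give a coupling with $\norm{\z_0-\z_1}_2^2\le C(\Delta+1+K/T)$. Choose it so that $\z_1$ is conditionally independent of $\bxi$ given $\z_0$. With $\ba=2(\z_0-\z_1)$, we have $\z=\z_1+(\bxi+\ba)/2$. If $\bxi+\ba$ were standard Gaussian and independent of $\z_1$, then $\z$ would have law $\Phi$. Data processing and convexity therefore give
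\[
D(\z\,\|\,\Phi)\le D(\bxi+\ba\mid\z_0,\z_1\,\|\,\Phi)=D(\bxi\mid\z_0\,\|\,\Phi)+\E\{\ba'\E(\bxi\mid\z_0)\}+\tfrac12\norm\ba_2^2 .
\]
By (F1), $\norm{\E(\bxi\mid\z_0)}_2^2\le2\Delta$. The right side is thus at most $2\Delta+\norm\ba_2^2$, which proves the lemma.
\end{proof}

\end{document}
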